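\documentclass[11pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\BB}{\mathbb B}
\newcommand{\CP}{\mathbb{CP}^1}
\newcommand{\F}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\PSL}{{\rm PSL}}
\newcommand{\PSU}{{\rm PSU}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Area}{Area}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
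\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\title{Degenerate surface groups in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct Zariski dense degenerate surface groups in every complex simple Lie group. They are strong limits of quasi-Hitchin representations, their non-trivial elements are loxodromic, and their limit sets in the full flag manifold are dendrites of Hausdorff dimension 2. They come in Lagrangian families, one through each singly degenerate Kleinian group of bounded geometry, and uncountably many of them lie in no relatively Anosov group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\G$ be the fundamental group of a closed oriented hyperbolic surface $\Sigma$. In 1970, Bers \cite{Ber70} discovered that a sequence of quasi-Fuchsian representations of $\G$ can converge to a discrete and faithful representation $\sigma:\G\to\PSL(2,\C)$ without parabolics, for which one of the two components of the domain of discontinuity has disappeared. These \emph{singly degenerate} groups shaped much of the later theory of hyperbolic 3-manifolds. Their limit set $\Lambda\subset\CP$ is a dendrite, obtained from the circle $\partial\G$ by collapsing the leaves of a geodesic lamination on $\Sigma$, the \emph{ending lamination}. The quotient map $c:\partial\G\to\Lambda$ is the \emph{Cannon--Thurston map}.

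Now replace $\PSL(2,\C)$ with a complex simple Lie group $G$ of adjoint type, such as $\PSL(d,\C)$, and let $\iota:\PSL(2,\C)\to G$ be the principal embedding. The role of quasi-Fuchsian groups is played by \emph{quasi-Hitchin} representations. They form the component of the space of Borel Anosov representations \cite{Lab06,GW12} that contains the compositions of quasi-Fuchsian representations with $\iota$. The problem of finding the higher rank counterpart of degenerate surface groups is raised by Mj \cite{Mj18}, and it belongs to the program of \cite[Section 13]{Wie18}. The composition $\iota\circ\sigma$ is of course a limit of quasi-Hitchin representations, but it is still a Kleinian group. The question is whether degenerate limits exist that are Zariski dense in $G$.

Our first result shows that they do. We say that $\sigma$ has \emph{bounded geometry} if $\HH^3/\sigma(\G)$ has positive injectivity radius, and we denote by $\F$ the full flag manifold of $G$. A subgroup of $G$ is \emph{transverse} if its divergent sequences are regular and its limit set in $\F$ consists of pairwise transverse flags (see \S\ref{ss:transverse}).

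\begin{thmA}\label{thm:A}
Let $\sigma:\G\to\PSL(2,\C)$ be singly degenerate with bounded geometry, and let $\BB$ be the complex unit ball of dimension $\frac12|\chi(\Sigma)|\dim_\C G$. There is a holomorphic family of representations $\rho_w:\G\to G$, $w\in\BB$, with $\rho_0=\iota\circ\sigma$, which embeds $\BB$ as a Lagrangian submanifold of the character variety and has the following properties:
\begin{enumerate}
\item Every $\rho_w$ is discrete and faithful, its image is transverse, and $\rho_w(\g)$ is loxodromic for all $\g\neq1$. No $\rho_w$ is a quasi-isometric embedding.
\item The limit set of $\rho_w(\G)$ is the image of an equivariant embedding $\xi_w:\Lambda\to\F$, and $\xi_w\circ c$ is a Cannon--Thurston map for $\rho_w$.
\item Every $\rho_w$ is a strong limit of quasi-Hitchin representations. If $G=\PSL(d,\C)$, these can be chosen fully hyperconvex.
\item For $w$ outside a proper analytic subset of $\BB$, the group $\rho_w(\G)$ is Zariski dense in $G$, even when $G$ is viewed as a real algebraic group.
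\end{enumerate}
\end{thmA}

By (1), these representations are not Anosov for any parabolic subgroup. Boundaries of spaces of Anosov representations have been investigated in other settings. Bobb--Farre \cite{BF26} consider coaffine representations, and Yao--Zhang \cite{YZ26} exhibit limits of Borel Anosov surface groups that are not Borel Anosov but remain quasi-isometrically embedded. To our knowledge, Theorem \ref{thm:A} gives the first Zariski dense surface groups in a simple group of higher rank whose limit set is a dendrite.

Our point of view comes from the work of Farre--Pozzetti--Viaggi \cite{FPV24}. They study a hyperconvex representation through its \emph{tangent projections}, which send the limit set to a projective line attached to each of its points, and they observe that these maps move holomorphically with the representation. In this way a higher rank representation becomes a quasi-conformal deformation of a Fuchsian group, laminated over the circle. We carry out this idea over the dendrite $\Lambda$. For every $t\in\Lambda$ and every simple root $\alpha$ we get a tangent projection $\xi^\alpha_{w,t}:\Lambda\to\CP$. Denote by $L^\alpha_{\rho_w}(\g)$ the eigenvalue gap of $\rho_w(\g)$ associated with $\alpha$, and by $\ell_\sigma(\g)$ the translation length of $\sigma(\g)$.

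\begin{thmA}\label{thm:B}
Let $\rho_w$ be as in Theorem \ref{thm:A} and set $K=\frac{1+|w|}{1-|w|}$.
\begin{enumerate}
\item Every $\xi^\alpha_{w,t}$ extends to a $K$-quasi-conformal homeomorphism of $\CP$.
\item We have $K^{-1}\ell_\sigma(\cdot)\le\log|L^\alpha_{\rho_w}(\cdot)|\le K\ell_\sigma(\cdot)$.
\item The limit set $\xi_w(\Lambda)\subset\F$ has Hausdorff dimension $2$, and its $2$-dimensional Hausdorff measure is zero.
\end{enumerate}
\end{thmA}

This contrasts with the Anosov case. By Canary--Zhang--Zimmer \cite{CZZ25}, a strongly irreducible hyperconvex Anosov subgroup of $\PSL(d,\C)$ whose simple root critical exponent is 2 comes from a lattice of $\PSL(2,\C)$.

There is a well-known source of distorted surface groups in higher rank: take an Anosov deformation of a closed hyperbolic 3-manifold group, for example a real projective one \cite{CLT07}, and restrict it to a virtual fiber. This produces nothing new near $\iota$, where the 3-manifold group is rigid \cite{Rag65}. Our last result says that most of our examples cannot be obtained by any such restriction.

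\begin{thmA}\label{thm:C}
Uncountably many ending laminations occur in Theorem \ref{thm:A}. For all but countably many of them, none of the groups $\rho_w(\G)$ is contained in an Anosov or relatively Anosov subgroup of $G$.
\end{thmA}

Here is a sketch of the construction. Write $\sigma$ as a limit of quasi-Fuchsian representations $\sigma_n$. Each $\iota\circ\sigma_n$ has a neighborhood of Anosov representations, but these neighborhoods shrink as $n\to\infty$. We show that they contain holomorphic balls of half dimension whose size does not shrink. To do so, we measure deformations on the 3-manifold $\HH^3/\sigma_n(\G)$ instead of on the surface. The Laplacian of the adjoint bundle has a spectral gap, which allows us to solve the flatness equation with constants independent of $n$. The resulting connections are uniformly small on the whole convex core, and this property survives in the limit. It implies that the limit set is close to a Veronese curve at every point and every scale. Hence the tangent projections are injective, and they define holomorphic motions of $\Lambda$.

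The spectral gap is due to Matsushima--Murakami \cite{MM63} and Raghunathan \cite{Rag65}, and the method for solving the equation is Kuranishi's \cite{Kur62}. For $G=\PSL(2,\C)$, related estimates were used by Kapovich \cite{Kap98} and Brock--Bromberg \cite{BB11} to study the renormalization and inflexibility phenomena of McMullen \cite{McM96}. We construct the boundary map by the usual contraction argument behind structural stability \cite{Sul85,Lab06}. The lower bound on the injectivity radius enters through the Sobolev inequality, and we do not treat degenerate groups of unbounded geometry.

\section{Degenerate groups and principal embeddings}

In this section we fix notation and state the results on Kleinian groups that we need.

\subsection{Singly degenerate groups}
We use the upper half-space model of $\HH^3$ with base point $o=(0,1)$. For a discrete and faithful $\sigma:\G\to\PSL(2,\C)$, we denote by $\Lambda_\sigma\subset\CP$ the limit set and by $\cH_\sigma\subset\HH^3$ its convex hull.

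\begin{dfn}[Singly degenerate group]
A discrete and faithful $\sigma$ without parabolics is \emph{singly degenerate} if $\CP-\Lambda_\sigma$ is non-empty and connected.
\end{dfn}

A sequence of representations converges \emph{strongly} if it converges pointwise and the images converge to the image of the limit in the Chabauty topology.

\begin{thm}\label{thm:kleinian}
Let $\sigma$ be singly degenerate with bounded geometry and ending lamination $\lambda$.
\begin{enumerate}
\item {\rm\cite{Min94}} The orbit map $\G\to\HH^3$ extends continuously to a surjection $c:\partial\G\to\Lambda_\sigma$. Two distinct points have the same image if and only if they are the endpoints of a leaf, or ideal vertices of a complementary region, of the lift of $\lambda$.
\item {\rm\cite{Bon86,Sul81,BJ97}} The manifold $\HH^3/\sigma(\G)$ is diffeomorphic to $\Sigma\times\R$, and $\Lambda_\sigma$ has area zero and Hausdorff dimension $2$.
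\item {\rm\cite{Min93,Min94,Min01}} There are quasi-Fuchsian representations $\sigma_n\to\sigma$ such that the injectivity radii of $\HH^3/\sigma_n(\G)$ have a common positive lower bound.
\item {\rm\cite{AC96}} The convergence is strong, and $\Lambda_{\sigma_n}\to\Lambda_\sigma$ in the Hausdorff topology.
\end{enumerate}
\end{thm}

Let us recall how (3) is obtained. The Teichm\"uller ray from the conformal boundary $X$ towards $\lambda$ stays in a thick part of Teichm\"uller space \cite{Min93}. If $Y_n$ diverges along this ray, the pairs $(X,Y_n)$ have uniformly bounded subsurface projections \cite{Raf05}. The corresponding quasi-Fuchsian manifolds then have uniformly bounded geometry \cite{Min01}, and they converge to $\sigma$ by the rigidity theorem of \cite{Min94}. In the same way, every ray contained in a thick part produces a singly degenerate group of bounded geometry. There are uncountably many such rays issuing from $X$ \cite{KW04}, so uncountably many laminations $\lambda$ occur.

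\subsection{The principal embedding}
We refer to \cite{Kos59} for the following facts. Let $B=TU$ be a Borel subgroup of $G$, with maximal torus $T$ and unipotent radical $U$, so that $\F=G/B$. We choose $\iota$ so that it sends dilations $z\mapsto\mu z$ to $T$ and translations $z\mapsto z+b$ to $U$. Every simple root $\alpha:T\to\C^*$ takes the value $\mu$ on the image of $z\mapsto\mu z$. There is a homomorphism $p_\alpha:U\to\C$ with
\[
p_\alpha(sus^{-1})=\alpha(s)\,p_\alpha(u)\quad\text{for }s\in T,\qquad p_\alpha\big(\iota(z\mapsto z+b)\big)=b.
\]
The \emph{Veronese curve} is the $\iota$-equivariant map $\nu:\CP\to\F$ with $\nu(\infty)=B$. The map $u\mapsto u\nu(0)$ identifies $U$ with the set of flags transverse to $\nu(\infty)$, and $T$ is the stabilizer of the pair $(\nu(\infty),\nu(0))$.

A compact real form of the Lie algebra $\fg$ containing $\iota(\mathfrak{su}(2))$ determines a Hermitian norm $|\cdot|$ on $\fg$ and a left invariant distance $d_G$ on $G$. We also fix a Riemannian distance $d_\F$ on $\F$. As a $\PSL(2,\C)$-module,
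\begin{equation}\label{e:splitting}
\fg=\bigoplus_iV_{m_i},\qquad V_m={\rm Sym}^{2m}(\C^2),
\end{equation}
where $m_i\ge1$ and each value occurs at most twice. We choose the summands orthogonal for both the Hermitian norm and the Killing form $\kappa$.

\subsection{Transverse subgroups}\label{ss:transverse}
A sequence $g_n\in G$ \emph{contracts} to $F\in\F$ if it converges to the constant map $F$ uniformly on some non-empty open subset of $\F$. In this case every simple root of the Cartan projection of $g_n$ tends to infinity, and $F$ does not depend on the open set \cite[Section 4]{KLP17}.

\begin{dfn}[Transverse subgroup]
The \emph{limit set} of a subgroup of $G$ is the closed set of flags to which its sequences contract. The subgroup is \emph{transverse} if every sequence of distinct elements has a contracting subsequence and any two distinct points of the limit set are transverse.
\end{dfn}

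Transverse subgroups are discrete. A faithful representation of $\G$ is Borel Anosov if and only if its image is transverse and its limit set is equivariantly homeomorphic to $\partial\G$ \cite{KLP17}. An element of $G$ is \emph{loxodromic} if it is conjugate to some $s\in T$ with $|\alpha(s)|>1$ for all simple roots, and the numbers $\alpha(s)$ are then its \emph{eigenvalue gaps}. A \emph{Cannon--Thurston map} for $\rho:\G\to G$ is a continuous equivariant map $\hat c:\partial\G\to\F$ such that, whenever $\g_n\to x\in\partial\G$, every subsequence of $\rho(\g_n)$ has a further subsequence contracting to $\hat c(x)$.

\section{Framed representations}

In this section we explain what it means for a representation to be uniformly close to $\iota\circ\sigma$ along the convex core, and we show that such a representation inherits the dynamics of $\sigma$. Here $\sigma:\G\to\PSL(2,\C)$ is any discrete and faithful representation without parabolics, and $\Lambda=\Lambda_\sigma$. We set
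\[
\cR_\sigma:=\{h\in\PSL(2,\C)\mid h0,h\infty\in\Lambda\},\qquad\cK:=\{k\in\PSL(2,\C)\mid d(o,ko)\le5\}.
\]

\begin{dfn}[Framing]\label{d:framing}
A \emph{$\delta$-framing} of $\rho:\G\to G$ over $\sigma$ is a map $\Phi:\cR_\sigma\to G$ such that:
\begin{itemize}
\item $\Phi(\sigma(\g)h)=\rho(\g)\Phi(h)$ for all $\g\in\G$ and $h\in\cR_\sigma$.
\item $d_G\big(\Phi(h)^{-1}\Phi(hk),\iota(k)\big)\le\delta$ whenever $k\in\cK$ and $h,hk\in\cR_\sigma$.
\end{itemize}
A family $(\rho_w,\Phi_w)$ is \emph{holomorphic} if all the maps $w\mapsto\rho_w(\g)$ and $w\mapsto\Phi_w(h)$ are.
\end{dfn}

For example, $\iota$ is a $0$-framing of $\iota\circ\sigma$.

\subsection{The boundary map}
Let $\mathfrak u^-$ be the sum of the negative root spaces. We use $Z\mapsto\exp(Z)\nu(\infty)$, $Z\in\mathfrak u^-$, as a chart around $\nu(\infty)$, and denote by $D$ its closed unit ball. Fix a compact neighborhood $\mathcal V\subset U$ of $\iota(z\mapsto z+1)$ on which no $p_\alpha$ vanishes. Then fix $\eta>0$ so small that:
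\begin{itemize}
\item[(a)] The closed $\eta$-neighborhood of $\frac12D$ in $\F$ is contained in $D$.
\item[(b)] Every triple of flags within $\eta$ of $(\nu(\infty),\nu(0),\nu(1))$ is a $G$-translate of $(\nu(\infty),\nu(0),v\nu(0))$ for some $v\in\mathcal V$.
\end{itemize}

We call \emph{step} an element of $G$ within distance $\delta$ of $\iota(z\mapsto\mu z)$, for some $\mu$ with $e\le|\mu|\le e^2$. In our chart $\iota(z\mapsto\mu z)$ is linear, of norm at most $1/e$. So, if $\delta$ is small, every step maps $D$ into itself and is $\frac12$-Lipschitz on it. We denote by $a$ the dilation $z\mapsto ez$.

\begin{prop}\label{p:boundary}
There is $\delta>0$, depending only on $G$, with the following property. Every $\delta$-framing $\Phi$ of $\rho$ determines a continuous $(\sigma,\rho)$-equivariant map $\xi:\Lambda\to\F$, sending distinct points to transverse flags, such that
\begin{equation}\label{e:close}
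d_\F\big(\Phi(h)^{-1}\xi(x),\,\nu(h^{-1}x)\big)\le\eta\qquad\text{for all }h\in\cR_\sigma,\ x\in\Lambda.
\end{equation}
In a holomorphic family, $\xi_w(x)$ is holomorphic in $w$. If $\Phi=\iota$, then $\xi=\nu$.
\end{prop}

\begin{proof}
Let $h\in\cR_\sigma$. All the $ha^n$ lie in $\cR_\sigma$, and each $\Phi(ha^n)^{-1}\Phi(ha^{n+1})$ is a step. Hence the sets $\Phi(h)^{-1}\Phi(ha^n)D$ are nested and have diameter at most $2^{1-n}$. We define
\[
\xi(h\infty):=\bigcap_{n\ge0}\Phi(ha^n)D=\lim_{n\to\infty}\Phi(ha^n)\nu(\infty).
\]

We check that this depends only on $h\infty$. Let $h'=hb\in\cR_\sigma$ with $b\infty=\infty$. For a suitable integer $m$, the element $k_n=a^{-n-m}ba^n$ lies in $\cK$ for all large $n$. As $\iota(k_n)$ fixes $\nu(\infty)$ and $\cK$ is compact, for small $\delta$ we get $\Phi(h'a^n)\nu(\infty)\in\Phi(ha^{n+m})D$. So the two limits agree. Equivariance is clear, and so is the last assertion. In a holomorphic family, the maps $w\mapsto\Phi_w(h)^{-1}\Phi_w(ha^n)\nu(\infty)\in D$ are holomorphic and converge uniformly, hence $\xi_w(x)$ is holomorphic.

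We now prove \eqref{e:close}. Given $\epsilon>0$, all steps map $\epsilon D$ into itself if $\delta$ is small enough, and then $\Phi(h)^{-1}\xi(h\infty)\in\epsilon D$ for every $h\in\cR_\sigma$. Let $x\in\Lambda$ and $z=h^{-1}x$. Consider the geodesic from $\infty$ to $z$ if $|z|\le1$, and the geodesic from $0$ to $z$ otherwise. It passes within distance 1 of $o$. Thus there is $k\in\cK$ with $hk\in\cR_\sigma$ and $k\infty=z$, and
\[
\Phi(h)^{-1}\xi(x)\in\Phi(h)^{-1}\Phi(hk)\,(\epsilon D).
\]
By compactness of $\cK$, the right hand side is within $\eta$ of $\iota(k)\nu(\infty)=\nu(z)$ as soon as $\epsilon$ and $\delta$ are small.

For continuity, fix $x=h\infty$ and $n$. If $y\in\Lambda$ is close enough to $x$, then $\nu((ha^n)^{-1}y)\in\frac12D$. By \eqref{e:close} and (a), we get $\xi(y)\in\Phi(ha^n)D$, and these sets shrink to $\xi(x)$.

Finally, any three distinct points $t,x,y\in\Lambda$ can be written as $h\infty,h0,h1$ with $h\in\cR_\sigma$. By \eqref{e:close} and (b),
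\begin{equation}\label{e:triple}
(\xi(t),\xi(x),\xi(y))\in G\cdot(\nu(\infty),\nu(0),v\nu(0))\quad\text{for some }v\in\mathcal V.
\end{equation}
In particular $\xi(t)$ and $\xi(x)$ are transverse.
\end{proof}

From now on we fix this $\delta$ and simply speak of \emph{framings}.

\subsection{Dynamics}
Let $\mathcal Q\subset G$ be the closed $\delta$-neighborhood of $\iota(\cK)$. It is compact.

\begin{lem}\label{l:steps}
Let $\Phi$ be a framing and let $h,h'\in\cR_\sigma$ satisfy $\ell:=d(ho,h'o)\ge10$. Then
\[
\Phi(h)^{-1}\Phi(h')=b\,g_1\cdots g_m\,b',
\]
where $b,b'\in\mathcal Q$, the $g_i$ are steps, and $|m-\ell|\le3$. Moreover, $\Phi(h')b'^{-1}D$ contains $\xi(y)$, where $y\in\Lambda$ is the forward endpoint of a geodesic that passes within distance $1$ of $ho$ and then of $h'o$.
\end{lem}

\begin{proof}
Choose coordinates in which $ho=(0,1)$ and $h'o=(0,e^\ell)$. Each of these points lies on a geodesic with endpoints in $\Lambda$, so there are $x,y\in\Lambda$ with $|x|\le1$ and $|y|\ge e^\ell$. The geodesic from $x$ to $y$ passes within distance 1 of both points. Choose $h_1\in\cR_\sigma$ with $h_10=x$, $h_1\infty=y$ and $d(h_1o,ho)\le1$, and choose $m$ with $d(h_1a^mo,h'o)\le2$. We take
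\[
b=\Phi(h)^{-1}\Phi(h_1),\qquad g_i=\Phi(h_1a^{i-1})^{-1}\Phi(h_1a^i),\qquad b'=\Phi(h_1a^m)^{-1}\Phi(h').
\]
Then $\Phi(h')b'^{-1}D=\Phi(h_1a^m)D$ contains $\xi(y)$.
\end{proof}

\begin{prop}\label{p:dynamics}
Suppose that $\rho$ has a framing over $\sigma$. Then:
\begin{enumerate}
\item $\rho$ is faithful, and $\rho(\G)$ is transverse with limit set $\xi(\Lambda)$. If $\sigma(\g_n)o\to y\in\Lambda$, then a subsequence of $\rho(\g_n)$ contracts to $\xi(y)$.
\item For $\g\neq1$, the element $\rho(\g)$ is loxodromic. Its attracting flag is the image under $\xi$ of the attracting fixed point of $\sigma(\g)$.
\item If $\sigma$ is quasi-Fuchsian, then $\rho$ is Borel Anosov. Otherwise, $\rho$ is not a quasi-isometric embedding.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Fix $h\in\cR_\sigma$ and suppose that $\sigma(\g_n)o\to y$. Apply Lemma \ref{l:steps} to $h$ and $h'=\sigma(\g_n)h$, and call $m_n,b_n',y_n$ the resulting data. Then $m_n\to\infty$ and $y_n\to y$. The element $\rho(\g_n)=\Phi(h')\Phi(h)^{-1}$ maps $\Phi(h)b_n'^{-1}D$ to a set of diameter $O(2^{-m_n})$ that contains $\xi(y_n)$. Along a subsequence $b_n'$ converges, so the sets $\Phi(h)b_n'^{-1}D$ contain a common open set, and $\rho(\g_n)$ contracts to $\xi(y)$.

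Every sequence of distinct elements of $\G$ has a subsequence of this kind, and every $y\in\Lambda$ occurs. Hence the kernel of $\rho$ is finite, and so trivial, and the limit set is $\xi(\Lambda)$. Transversality follows from Proposition \ref{p:boundary}.

(2) Choose $h\in\cR_\sigma$ so that $h^{-1}\sigma(\g)h$ is a dilation $z\mapsto\mu z$ with $|\mu|>1$. The element $\rho(\g)$ fixes the transverse flags $\xi(h\infty)$ and $\xi(h0)$, so it is conjugate into $T$. For large $n$, the dilation $z\mapsto\mu^nz$ is a product of dilations with multipliers of modulus in $[e,e^2]$. Thus $\Phi(h)^{-1}\rho(\g^n)\Phi(h)$ is a product of steps, and $\xi(h\infty)\in\Phi(h)D$ is an attracting fixed point.

(3) The first claim follows from (1) and \S\ref{ss:transverse}. By Lemma \ref{l:steps}, the distance $d_G(1,\rho(\g))$ is bounded above by an affine function of $d(o,\sigma(\g)o)$. If $\rho$ is a quasi-isometric embedding, then so is the orbit map of $\sigma$, and $\sigma$ is quasi-Fuchsian.
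\end{proof}

\section{Tangent projections and holomorphic motions}\label{s:laminated}

In this section we extend the laminated picture of \cite{FPV24} to framed representations, and we use it to measure their limit sets. Let $\rho$ be framed over $\sigma$, with boundary map $\xi$.

\begin{dfn}[Tangent projection]
Given $t\in\Lambda$, choose $g\in G$ with $g\nu(\infty)=\xi(t)$. For $x\in\Lambda-\{t\}$ write $\xi(x)=g\,u(x)\,\nu(0)$ with $u(x)\in U$. The \emph{tangent projection} associated with the simple root $\alpha$ is the map $\xi^\alpha_t:\Lambda\to\CP$ given by
\[
\xi_t^\alpha(x):=p_\alpha(u(x)),\qquad\xi_t^\alpha(t):=\infty.
\]
\end{dfn}

A different choice of $g$ changes $\xi^\alpha_t$ by an affine map. For $G=\PSL(d,\C)$ and the $k$-th simple root, we recover the map $x\mapsto[x^{d-k}\cap t^{k+1}]\in\mathbb P(t^{k+1}/t^{k-1})$ of \cite{FPV24}, where $x^j$ is the $j$-dimensional subspace of $\xi(x)$. A Borel Anosov representation is \emph{fully hyperconvex} when all these maps are injective.

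\begin{prop}\label{p:tangent}
Every tangent projection $\xi^\alpha_t$ is injective. Moreover, for $x,y$ in a compact subset $A\subset\Lambda-\{t\}$,
\[
d_\F(\xi(x),\xi(y))\asymp\max_\alpha|\xi^\alpha_t(x)-\xi^\alpha_t(y)|,
\]
with multiplicative constants independent of $x$ and $y$.
\end{prop}

\begin{proof}
Let $x\ne y$. The element $gu(x)$ maps the triple $(\nu(\infty),\nu(0),u(x)^{-1}u(y)\nu(0))$ to $(\xi(t),\xi(x),\xi(y))$. Comparing with \eqref{e:triple}, we find $s\in T$ and $v\in\mathcal V$ with $u(x)^{-1}u(y)=svs^{-1}$. Therefore
\[
\xi^\alpha_t(y)-\xi^\alpha_t(x)=\alpha(s)\,p_\alpha(v)\neq0,
\]
and $|\alpha(s)|\asymp|\xi^\alpha_t(y)-\xi^\alpha_t(x)|$.

Suppose now that $x,y\in A$. As $u(A)$ is compact, the numbers $|\alpha(s)|$ are bounded, and
\[
d_\F(\xi(x),\xi(y))\asymp|\log(u(x)^{-1}u(y))|=|\Ad(s)\log v|.
\]
Every positive root is a product of simple roots, so the last term is at most a constant times $\max_\alpha|\alpha(s)|$. The opposite inequality holds because $p_\alpha$ is smooth.
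\end{proof}

\begin{thm}\label{thm:motion}
Let $\sigma$ be singly degenerate with bounded geometry. Let $(\rho_w,\Phi_w)$, $w\in\BB$, be a holomorphic family of representations framed over $\sigma$, with $\Phi_0=\iota$. Then the three conclusions of Theorem \ref{thm:B} hold.
\end{thm}

\begin{proof}
Restricting to a complex line through the origin, we may assume that $\BB$ is a disk.

(1) Choose a coordinate on $\CP$ in which $t=\infty$ and $0,1\in\Lambda$, and normalize $\xi^\alpha_{w,t}$ to fix $0$ and $1$. This map is injective by Proposition \ref{p:tangent}. By Proposition \ref{p:boundary}, it depends holomorphically on $w$ and is the identity for $w=0$. So it is a holomorphic motion of $\Lambda$. By S{\l}odkowski's theorem \cite{Slo91}, it extends to a $K$-quasi-conformal homeomorphism $f_\alpha$ of $\CP$.

(2) By Proposition \ref{p:dynamics}, the gap $L^\alpha_{\rho_w}(\g)$ has modulus greater than 1. It is holomorphic in $w$, because the attracting and repelling flags are. Thus $\log|L^\alpha_{\rho_w}(\g)|$ is a positive harmonic function, equal to $\ell_\sigma(\g)$ at the origin, and Harnack's inequality gives the claim.

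(3) Quasi-conformal homeomorphisms preserve the class of sets of area zero and the class of sets of Hausdorff dimension 2 \cite{GV73}. By Theorem \ref{thm:kleinian}, the set $f_\alpha(\Lambda)$ belongs to both. By Proposition \ref{p:tangent}, $f_\alpha(\Lambda-\{t\})$ is a locally Lipschitz image of $\xi_w(\Lambda-\{t\})$. Hence $\xi_w(\Lambda)$ has dimension at least 2.

For the upper bound, let $A\subset\Lambda-\{t\}$ be compact, and let $\mathcal S_j$ be the set of closed dyadic squares of side $2^{-j}$ that meet $A$. Since $f_\alpha$ is quasi-symmetric on $\C$, the ratio $(\diam f_\alpha(S))^2/\Area f_\alpha(S)$ is bounded over all squares $S$. Proposition \ref{p:tangent} then gives
\[
\sum_{S\in\mathcal S_j}\big(\diam\xi_w(S\cap A)\big)^2\le{\rm const}\cdot\sum_\alpha\Area f_\alpha\Big(\bigcup_{S\in\mathcal S_j}S\Big).
\]
As $j\to\infty$, each area on the right tends to $\Area f_\alpha(A)=0$. So $\xi_w(A)$ has 2-dimensional Hausdorff measure zero, and countably many such sets cover $\xi_w(\Lambda-\{t\})$.
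\end{proof}

\section{Flat connections on quasi-Fuchsian manifolds}\label{s:flat}

For the rest of the paper $\sigma$ is singly degenerate with bounded geometry, and $\sigma_n\to\sigma$ is the sequence given by Theorem \ref{thm:kleinian}. We set $M=\HH^3/\sigma(\G)$ and $M_n=\HH^3/\sigma_n(\G)$. In this section we construct families of flat connections of definite size on a neighborhood of the convex core of $M_n$ (Proposition \ref{p:kuranishi}). We always take $n$ large, and \emph{uniform} means independent of $n$.

\subsection{The spectral gap}
Let $E_n\to M_n$ and $E\to M$ be the flat bundles with fiber $\fg$ and holonomies $\Ad\iota\sigma_n$ and $\Ad\iota\sigma$. They carry the Hermitian metric
\[
|Z|_p:=|\Ad(\iota(h))^{-1}Z|,\qquad p=ho\in\HH^3.
\]
The bracket and the Killing form are flat and uniformly bounded for this metric. The splitting \eqref{e:splitting} is flat and orthogonal, and all the linear operators below preserve it.

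We denote by $W^s$ the space of $E_n$-valued forms with $s$ derivatives in $L^2$, taken with respect to the homogeneous metric connection $\nabla$. Since the injectivity radii are bounded below, the inclusion $W^3\subset C^1$ and the products $W^s\times W^s\to W^s$, for $s=2,3$, are uniformly bounded.

Let $d_n$ be the flat differential and $\Box=d_nd_n^*+d_n^*d_n$.

\begin{thm}[{\cite{MM63,Rag65}, see also \cite{MP12}}]\label{thm:gap}
Every smooth compactly supported $E_n$-valued form $\beta$ satisfies $\langle\Box\beta,\beta\rangle_{L^2}\ge\|\beta\|^2_{L^2}$.
\end{thm}

Indeed, write $d_n=d_\nabla+A$, where $A$ is algebraic. The formula of Matsushima--Murakami reads
\[
\Box=(d_\nabla d_\nabla^*+d_\nabla^*d_\nabla)+(AA^*+A^*A).
\]
On the summand $V_m$, the last term equals $m(m+1)$ in degrees 0 and 3, and has eigenvalues $m^2$, $m^2+m+1$ and $(m+1)^2$ in degrees 1 and 2. Here we use that \eqref{e:splitting} has no trivial summand.

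As $M_n$ is complete, $\Box$ is essentially self-adjoint, so it has an inverse of norm at most 1 on $L^2$. By the local elliptic estimates, which are the same at every point, $\Box^{-1}:W^s\to W^{s+2}$ is uniformly bounded. It commutes with $d_n$. Hence $Q_n:=d_n^*\Box^{-1}:W^s\to W^{s+1}$ is uniformly bounded and
\begin{equation}\label{e:Q}
d_nQ_n+Q_nd_n=1\qquad\text{on }M_n.
\end{equation}

\subsection{Removing one end}
Equation \eqref{e:Q} shows that $M_n$ has no square integrable deformations. To find some, we cut off the end that stays geometrically finite.

Choose a product region $C=\Sigma\times[0,3]$ in the geometrically finite end of $M\cong\Sigma\times\R$, at distance greater than 2 from the convex core. By strong convergence, there are embeddings $j_n:C\to M_n$ whose lifts $\tilde j_n$ are $(\sigma,\sigma_n)$-equivariant and converge to the inclusion, smoothly on compact sets. Since the limit sets converge, $j_n(C)$ misses the closed 1-neighborhood of the convex core of $M_n$. We identify $C$ with $j_n(C)$.

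The inclusion $C\subset M_n\cong\Sigma\times\R$ is a homotopy equivalence, so $M_n-C$ has two components. Let $N_n$ be the union of $C$ with the component that contains the convex core, and let $N_n'$ be the union of $C$ with the other one. By van Kampen's theorem, $\pi_1(N_n)=\G$. Up to a subsequence and to reversing the interval, $\partial N_n=\Sigma\times\{3\}$. Fix a smooth function $\psi$ on $C$ equal to 1 on $\Sigma\times[0,1]$ and to 0 on $\Sigma\times[2,3]$. Extend it to $M_n$ by 1 on $N_n-C$ and by 0 on $N_n'-C$.

We also identify $E_n|_C$ with $E|_C$. At a point $p$ of the lift of $C$, we use the isometry of $\HH^3$ that sends $p$ to $\tilde j_n(p)$ and whose derivative is the orthogonal part of $d_p\tilde j_n$. This identification preserves the metric, the bracket and the splitting. On $C$ we then have $d_n=d+\tau_n$, where $d$ is the flat differential of $E$ and $\tau_n$ is an operator of order zero whose coefficients tend to 0 smoothly.

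\begin{lem}\label{l:collar}
There are operators $R_n$ of degree $-1$, defined on forms of degrees $2$ and $3$ on $C$ and uniformly bounded on $W^2$ and $W^3$, such that $d_nR_n+R_nd_n=1$ on $2$-forms of class $W^3$.
\end{lem}

\begin{proof}
The group $\sigma(\G)$ is Zariski dense in $\PSL(2,\C)$, so it fixes no non-zero vector of $\fg$. By Poincar\'e duality, $H^j(C,E)=H^j(\G,\fg)$ vanishes for $j\neq1$. Hodge theory on the compact manifold $C$, with absolute boundary conditions, gives an operator $R:W^s\to W^{s+1}$ with $dR+Rd=1$ in degrees 2 and 3. In these degrees, the operator
\[
I_n:=d_nR+Rd_n=1+\tau_nR+R\tau_n
\]
commutes with $d_n$ and tends to the identity in norm on $W^2$ and $W^3$. We set $R_n:=RI_n^{-1}$.
\end{proof}

\begin{lem}\label{l:homotopy}
There are operators $J_n$ of degree $-1$, defined on forms of degrees $2$ and $3$ on $N_n$ and uniformly bounded on $W^2$ and $W^3$, such that $d_nJ_n+J_nd_n=1$ on $2$-forms of class $W^3$.
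\end{lem}

\begin{proof}
For a form $\beta$ on $N_n$, we write $R_n\beta$ for $R_n(\beta|_C)$. The form
\[
X_n\beta:=\psi\beta+d\psi\wedge R_n\beta
\]
vanishes near $\partial N_n$, so it extends by zero to $M_n$. If $\beta$ has degree 2, Lemma \ref{l:collar} gives
\[
d_nX_n\beta=\psi\,d_n\beta+d\psi\wedge(\beta-d_nR_n\beta)=X_nd_n\beta.
\]
Define $J_n\beta:=(Q_nX_n\beta)|_{N_n}+(1-\psi)R_n\beta$. Using \eqref{e:Q}, we get
\[
(d_nJ_n+J_nd_n)\beta=X_n\beta+(1-\psi)\beta-d\psi\wedge R_n\beta=\beta.\qedhere
\]
\end{proof}

\subsection{Infinitesimal deformations}
The space $H^1(C,E_n)$ carries Goldman's symplectic form $([\beta_1],[\beta_2])\mapsto\int_\Sigma\kappa(\beta_1\wedge\beta_2)$ \cite{Gol84}. Let $\cL_n$ and $\cL_n'$ be the subspaces of classes represented by closed forms of class $W^3$ on $N_n$ and on $N_n'$, respectively. Given a $d_n$-closed 1-form $\zeta$ of class $W^3$ on $C$, we define a form on $N_n$ by
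\[
\beta_n(\zeta):=(1-\psi)\zeta+Q_n(d\psi\wedge\zeta).
\]
The linear maps $\beta_n$ are uniformly bounded on $W^3$.

\begin{lem}\label{l:lagrangian}
We have $H^1(C,E_n)=\cL_n\oplus\cL_n'$. The form $\beta_n(\zeta)$ is closed and represents $P_n[\zeta]$, where $P_n$ is the projection to $\cL_n$. This projection preserves the splitting \eqref{e:splitting}, and on each summand its rank is half the dimension.
\end{lem}

\begin{proof}
Let $\beta_1,\beta_2$ be closed 1-forms of class $W^3$ on $N_n$. The 2-form $\omega=\kappa(\beta_1\wedge\beta_2)$ is closed and integrable. Let $\varphi$ be a compactly supported function on $N_n$, with $|d\varphi|\le1$, which equals 1 on a large compact set containing $C$. By Stokes' theorem,
\[
\Big|\int_\Sigma\omega\Big|=\Big|\int_{N_n}d\varphi\wedge\omega\Big|,
\]
and the right hand side can be made arbitrarily small. So $\cL_n$ is isotropic. The same holds for $\cL_n'$.

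The form $d\psi\wedge\zeta$ is closed and compactly supported, so $d_nQ_n(d\psi\wedge\zeta)=d\psi\wedge\zeta$ by \eqref{e:Q}. Hence $\beta_n(\zeta)$ is closed on $N_n$, and $\psi\zeta-Q_n(d\psi\wedge\zeta)$ is closed on $N_n'$. On $C$ these two forms add up to $\zeta$. Thus the isotropic subspaces $\cL_n$ and $\cL'_n$ span $H^1(C,E_n)$, and so they are complementary Lagrangians. The argument applies to each summand separately, since $\kappa$ is non-degenerate on it.
\end{proof}

Choose smooth closed forms $\zeta_1,\dots,\zeta_q$ on $C$, each with values in one summand of \eqref{e:splitting}, that represent a basis of $H^1(C,E)$. Here $q=|\chi(\Sigma)|\dim_\C G$. The forms
\[
\zeta_{i,n}:=\zeta_i-R_nd_n\zeta_i
\]
are $d_n$-closed and converge to $\zeta_i$ in $W^3$. For $w\in\C^q$ we set $\beta_{n,w}:=\beta_n(\sum_iw_i\zeta_{i,n})$.

\subsection{The flatness equation}

\begin{prop}\label{p:kuranishi}
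There are uniform constants $r,c_0>0$ and holomorphic maps $w\mapsto\theta_{n,w}$, from $\{w\in\C^q\mid|w|<r\}$ to the $1$-forms of class $W^3$ on $N_n$, such that
\[
d_n\theta_{n,w}+\tfrac12[\theta_{n,w},\theta_{n,w}]=0,\qquad\|\theta_{n,w}\|_{W^3}\le c_0|w|,
\]
and whose derivative at the origin is $w\mapsto\beta_{n,w}$.
\end{prop}

\begin{proof}
The quadratic map $\theta\mapsto J_n[\theta,\theta]$ and the linear map $w\mapsto\beta_{n,w}$ are uniformly bounded in $W^3$. By the contraction principle, for $w$ in a uniform ball the equation
\[
\theta=\beta_{n,w}-\tfrac12J_n[\theta,\theta]
\]
has a unique small solution $\theta=\theta_{n,w}$, and $\|\theta\|_{W^3}\le2\|\beta_{n,w}\|_{W^3}$. It is a uniform limit of polynomials in $w$, hence holomorphic, and it has the required derivative.

Let $F=d_n\theta+\frac12[\theta,\theta]$. Since $\beta_{n,w}$ is closed, Lemma \ref{l:homotopy} and the Jacobi identity $[[\theta,\theta],\theta]=0$ give
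\[
F=\tfrac12J_nd_n[\theta,\theta]=J_n[d_n\theta,\theta]=J_n[F,\theta].
\]
If $r$ is small enough, this implies $\|F\|_{W^2}\le\frac12\|F\|_{W^2}$. Thus $F=0$.
\end{proof}

\section{Passing to the limit, proof of Theorems \ref{thm:A} and \ref{thm:B}}

We now show that the holonomies of these connections are framed, let $n$ tend to infinity, and check that the limiting family contains Zariski dense representations.

\subsection{Holonomy}
Fix $h_0\in\cR_\sigma$ and set $p_0=h_0o$. The preimage $\tilde N_n\subset\HH^3$ of $N_n$ is simply connected. It contains the 1-neighborhood $\cH_n$ of $\cH_{\sigma_n}$, which is convex and contains $p_0$.

Lift $\theta_{n,w}$ to a $\fg$-valued form of class $C^1$ on $\tilde N_n$. By Proposition \ref{p:kuranishi}, there is a unique map $f_{n,w}:\tilde N_n\to G$ with $f_{n,w}^{-1}df_{n,w}=\theta_{n,w}$ and $f_{n,w}(p_0)=1$. It depends holomorphically on $w$, and $f_{n,0}=1$. By uniqueness, there is a representation $\rho_{n,w}:\G\to G$ such that
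\begin{equation}\label{e:equivariance}
f_{n,w}(\sigma_n(\g)p)=\rho_{n,w}(\g)\,f_{n,w}(p)\,\iota\sigma_n(\g)^{-1}.
\end{equation}
For $ho\in\cH_n$, we define $\Phi_{n,w}(h):=f_{n,w}(ho)\,\iota(h)$.

\begin{lem}\label{l:framed}
After decreasing $r$ uniformly, both conditions of Definition \ref{d:framing} hold for $\sigma_n$, $\rho_{n,w}$ and $\Phi_{n,w}$ on the whole set $\{h\mid ho\in\cH_n\}$. The representations $\rho_{n,w}$ are quasi-Hitchin, and they are fully hyperconvex if $G=\PSL(d,\C)$.
\end{lem}

\begin{proof}
Equivariance is \eqref{e:equivariance}. Let $k\in\cK$, and suppose that $p=ho$ and $p'=hko$ lie in $\cH_n$. Then
\[
d_G\big(\Phi_{n,w}(h)^{-1}\Phi_{n,w}(hk),\iota(k)\big)=d_G\big(f_{n,w}(p')\iota(hk),f_{n,w}(p)\iota(hk)\big)\le\int_{[p,p']}|\theta_{n,w}|_{p'}.
\]
The segment $[p,p']$ lies in $\cH_n$ and has length at most 5, so the norms $|\cdot|_x$ at its points are uniformly comparable with $|\cdot|_{p'}$. By the Sobolev inequality, the integral is at most a uniform multiple of $|w|$. It is less than $\delta$ if $r$ is small.

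By Proposition \ref{p:dynamics}, all the $\rho_{n,w}$ are Borel Anosov. They form a connected family containing $\iota\circ\sigma_n$, so they are quasi-Hitchin. Hyperconvexity follows from Proposition \ref{p:tangent}.
\end{proof}

\subsection{The limiting family}
Every compact subset of the open $\frac12$-neighborhood of $\cH_\sigma$ lies in $\cH_n$ for large $n$. On this neighborhood, the maps $(w,p)\mapsto f_{n,w}(p)$ are holomorphic in $w$, and they are locally bounded and locally Lipschitz in $p$ with uniform constants. So a subsequence converges locally uniformly to a map $f_w(p)$, holomorphic in $w$.

By \eqref{e:equivariance}, the representations $\rho_{n,w}$ converge to a holomorphic family $\rho_w$ with $\rho_0=\iota\circ\sigma$. By Lemma \ref{l:framed}, the maps
\[
\Phi_w(h):=f_w(ho)\,\iota(h),\qquad h\in\cR_\sigma,
\]
form a holomorphic family of framings of $\rho_w$ over $\sigma$, with $\Phi_0=\iota$.

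\begin{lem}\label{l:strong}
For every $w$, the convergence $\rho_{n,w}\to\rho_w$ is strong.
\end{lem}

\begin{proof}
Suppose that $\rho_{n,w}(\g_n)$ converges along a subsequence. We have to show that the limit lies in $\rho_w(\G)$. Choose $h_n\in\cR_{\sigma_n}$ converging to $h_0$. Then $\Phi_{n,w}(h_n)$ is bounded, and so is $\Phi_{n,w}(h_n)^{-1}\Phi_{n,w}(\sigma_n(\g_n)h_n)$. A product of $m$ steps is $2^{-m}$-Lipschitz on $D$, so it leaves every compact subset of $G$ as $m\to\infty$. By Lemma \ref{l:steps}, the sequence $\sigma_n(\g_n)$ is therefore bounded.

Since $\sigma_n\to\sigma$ strongly, a further subsequence of $\sigma_n(\g_n)$ converges to some $\sigma(\g)$. Then $\sigma_n(\g^{-1}\g_n)\to1$. The bound on the injectivity radius forces $\g_n=\g$ for large $n$, and the limit is $\rho_w(\g)$.
\end{proof}

The representation $\rho_0$ is irreducible with trivial centralizer. Hence the character variety is smooth at $[\rho_0]$, with tangent space $H^1(\G,\fg)$ \cite{Gol84}. We identify this space with $\C^q$ by means of the basis $[\zeta_i]$.

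\begin{lem}\label{l:derivative}
The derivative of $w\mapsto[\rho_w]$ at the origin is a projection $P$. It preserves the splitting $H^1(\G,\fg)=\bigoplus_iH^1(\G,V_{m_i})$, and on each summand its rank is half the dimension. Moreover, the pull-back of Goldman's form under $w\mapsto[\rho_w]$ vanishes.
\end{lem}

\begin{proof}
The spaces of cocycles and of coboundaries for $\Ad\iota\sigma_n$ have the same dimensions as those for $\Ad\iota\sigma$, so they converge to them. Hence the classes $[\zeta_{i,n}]$ form a basis of $H^1(C,E_n)$, and a convergent sequence of cocycles has convergent coordinates in these bases.

By \eqref{e:equivariance}, the derivative at the origin of $w\mapsto\rho_{n,w}$ sends $w$ to the cocycle
\[
\g\mapsto\int_{p_0}^{\sigma_n(\g)p_0}\beta_{n,w}.
\]
By Lemma \ref{l:lagrangian}, the class of this cocycle is $P_nw$. Since $\rho_{n,w}\to\rho_w$ locally uniformly and holomorphically, the derivatives converge, and the matrices $P_n$ converge to $P$. The first two assertions follow, because the rank of a projection is its trace.

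At any $w$, the partial derivatives of $\theta_{n,w}$ are forms of class $W^3$ on $N_n$ that are closed for the flat connection $d_n+\ad\theta_{n,w}$. This connection preserves $\kappa$. As in the proof of Lemma \ref{l:lagrangian}, the Goldman pairing of two such forms vanishes. This property passes to the limit.
\end{proof}

\subsection{Zariski density}

\begin{prop}\label{p:irreducible}
There is $w$ in the image of $P$ such that $\Ad\rho_{tw}$ acts irreducibly on $\fg$ for all small $t>0$.
\end{prop}

\begin{proof}
By Lemma \ref{l:derivative}, the image of $P$ is a sum of subspaces of the $H^1(\G,V_{m_i})$, each of dimension at least $2m_i+1\ge3$. Choose $w$ in it with all components non-zero. If some $V_m$ occurs twice in \eqref{e:splitting}, we also require the two corresponding components to be linearly independent in $H^1(\G,V_m)$. By Schur's lemma and complete reducibility, we then have
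\begin{equation}\label{e:generic}
\pi_*w\neq0\quad\text{for every non-zero morphism }\pi:\fg\to V
\end{equation}
of finite dimensional holomorphic $\PSL(2,\C)$-modules. Write
\[
\rho_{tw}(\g)=\exp\big(t\,u(\g)+o(t)\big)\rho_0(\g),
\]
so that $u$ is a cocycle representing $Pw=w$.

Suppose that $t_j\to0$ and that $\Ad\rho_{t_jw}$ preserves a proper non-zero complex subspace $\fh_j'\subset\fg$. Up to a subsequence, $\fh_j'$ converges in a Grassmannian to a subspace $\fh$. This subspace is invariant under $\sigma(\G)$, hence it is a $\PSL(2,\C)$-submodule. The submodules are the fixed points of $\PSU(2)$ in the Grassmannian. So they form a compact submanifold, whose tangent space at $\fh$ consists of the invariant vectors in $\Hom(\fh,\fh^\perp)$.

Let $\fh_j$ be a submodule closest to $\fh_j'$, and write $\fh_j'$ as the graph of $Z_j\in\Hom(\fh_j,\fh_j^\perp)$. Then $\fh_j\to\fh$ and $Z_j\to0$. By the choice of $\fh_j$, every accumulation point of $Z_j/|Z_j|$ is orthogonal to the invariant vectors. The invariance of $\fh_j'$ reads
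\[
Z_j=\g\cdot Z_j+t_j\,\pi_j(u(\g))+o(t_j)\qquad\text{for every }\g\in\G,
\]
where $\g$ acts through $\rho_0$ and $\pi_j(Y)$ is the component of $\ad Y$ in $\Hom(\fh_j,\fh_j^\perp)$.

If $|Z_j|/t_j$ were unbounded, then dividing by $|Z_j|$ would produce an invariant accumulation point of $Z_j/|Z_j|$, which is impossible. So a subsequence of $Z_j/t_j$ converges to some $Z$, and $\pi(u(\g))=Z-\g\cdot Z$. Here $\pi:\fg\to\Hom(\fh,\fh^\perp)$ is the limit of the $\pi_j$. It is a morphism of modules, and it is non-zero because $\fh$ is not an ideal. This contradicts \eqref{e:generic}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
Restrict the family $\rho_w$ to a small ball around the origin in the image of $P$, and rescale this ball to $\BB$. By Lemma \ref{l:derivative}, the map $w\mapsto[\rho_w]$ is a Lagrangian embedding.

Properties (1) and (2) of Theorem \ref{thm:A} follow from Propositions \ref{p:boundary} and \ref{p:dynamics}, together with Theorem \ref{thm:kleinian}(1). Property (3) follows from Lemmas \ref{l:framed} and \ref{l:strong}. Theorem \ref{thm:B} follows from Theorem \ref{thm:motion}.

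It remains to prove (4). As $\Lambda_\sigma$ is not contained in a circle, some $\sigma(\g)$ has a non-real multiplier $\mu$. The eigenvalues of $\Ad\rho_0(\g)$ are powers of $\mu$, and they include $\mu$ but not $\bar\mu$. So the characteristic polynomial of $\Ad\rho_0(\g)$ is not real. If the ball was chosen small enough, the same holds for all $\Ad\rho_w(\g)$.

By Burnside's theorem, the set of $w\in\BB$ for which $\Ad\rho_w$ is reducible is analytic, and by Proposition \ref{p:irreducible} it is proper. Take $w$ outside this set, and let $\fh\ne0$ be the Lie algebra of the real Zariski closure of $\rho_w(\G)$. The complex subspaces $\fh+i\fh$ and $\fh\cap i\fh$ are invariant, so either $\fh=\fg$ or $\fh$ is a real form of $\fg$. In the second case $\Ad\rho_w(\g)$ would have a real characteristic polynomial. Hence $\fh=\fg$.
\end{proof}

\section{Relatively Anosov groups, proof of Theorem \ref{thm:C}}

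We conclude with a counting argument. We use two properties of a subgroup $\G'<G$ that is Anosov or relatively Anosov with respect to a proper parabolic subgroup $\mathsf P$, which we may assume to be conjugate to its opposite \cite{KL23,ZZ22}:
\begin{itemize}
\item The group $\G'$ is hyperbolic relative to a finite, possibly empty, collection of finitely generated virtually nilpotent subgroups. In particular, it is finitely presented \cite{Osi06}.
\item Its limit set in $G/\mathsf P$ is equivariantly homeomorphic to its Bowditch boundary.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:C}]
The first assertion was explained after Theorem \ref{thm:kleinian}. Suppose that $\rho_w(\G)$ is contained in a group $\G'$ as above. By transversality, $\xi_w(\Lambda_\sigma)$ projects injectively to $G/\mathsf P$. Its image is a minimal closed $\G$-invariant subset of the limit set of $\G'$.

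A non-elementary subgroup of a convergence group has a unique minimal closed invariant set. So the $\G$-space $\Lambda_\sigma$ is determined, up to equivariant homeomorphism, by the abstract group $\G'$, its peripheral subgroups, and the homomorphism $\G\to\G'$. Up to isomorphism there are only countably many such data.

On the other hand, the $\G$-space $\Lambda_\sigma$ determines the ending lamination. Indeed, the map $c$ sends the attracting fixed point of each $\g\neq1$ in $\partial\G$ to the attracting fixed point of $\g$ in $\Lambda_\sigma$. These points are dense in $\partial\G$, so the $\G$-space determines $c$. By Theorem \ref{thm:kleinian}(1), the fibers of $c$ determine $\lambda$. Therefore only countably many ending laminations can arise from subgroups of Anosov or relatively Anosov groups.
\end{proof}

\end{document}
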